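\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\QQ{\mathbb Q}\def\CC{\mathbb C}\def\ZZ{\mathbb Z}\def\GG{\mathbb G}
\def\cD{\mathcal D}\def\cT{\mathcal T}\def\cE{\mathcal E}
\def\cX{\mathcal X}\def\cV{\mathcal V}\def\cK{\mathcal K}
\def\Gr{\mathrm{Gr}}\def\Hom{\mathrm{Hom}}\def\Ext{\mathrm{Ext}}
\def\Log{\mathrm{Log}}\def\CH{\mathrm{CH}}

\begin{document}

\title[Arithmetic of degenerating Calabi-Yau VHS]{Arithmetic of degenerating Calabi-Yau VHS:\\ $\zeta(3)$ in every dimension, and the limit motives of fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

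\subjclass[2020]{14D07, 14C15, 14E30, 14J32, 19F27}

\begin{abstract}
A conjecture of Green, Griffiths and Kerr predicts that the Tate extensions in the limiting mixed Hodge structure of a degeneration over a number field come from algebraic $K$-theory. We show that every large complex structure limit of Calabi-Yau fourfolds is a mixed Artin-Tate motive, and deduce the conjecture for it, with rational coefficients, over a field splitting its graded pieces. For principal variations arising from Calabi-Yau $n$-folds, with $n$ arbitrary, we prove the conjecture for extensions of $\QQ(-m)$ by $\QQ(0)$ with $m\le4$. Over $\QQ$, the third extension class is thus a rational multiple of $\zeta(3)$. No mirror, toric structure or rigidity is assumed. The proofs rest on a factorization of $N^{n-3}$ through a mixed Artin-Tate motive.
\end{abstract}
\maketitle

\section{Introduction}

Zeta values appear when the periods of a Calabi-Yau family are expanded at a point of maximal unipotent monodromy. The explanation proposed in \cite{GGK} is that the extension classes of the limiting mixed Hodge structure (LMHS) are regulators of $K$-theory classes of the ground field; see Conjecture \ref{ggk}. For principal variations of Hodge structure (VHS), whose Hodge numbers are $(1,\dots,1)$, this was tested by da Silva, Kerr and Pearlstein \cite{dSKP} on examples from mirror symmetry and middle convolution.

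Most of the evidence is of that kind: the periods are computed, and zeta values are found in the answer. This has been done for toric mirror families \cite{Ir,AGIS}, for hypergeometric equations \cite{BV,Ke}, and for generic degenerations of hypersurfaces \cite{AM}. Kim and Yang \cite{KY,Ya} related such computations to Ayoub's limit motive and to a Hodge-type conjecture for mixed Tate motives. The closest general result is Vologodsky's \cite{Vo1}. He applied the motivic Albanese functor to the limit motive, which controls the first extension class, the logarithm.

The limit motive exists, so the difficulty is to show that it is mixed Tate. It is assembled from the strata of a special fiber. For threefolds these can be taken rationally connected of dimension at most $3$, and their motives are understood \cite{BlS}. From dimension $4$ on they are not: one cannot exclude summands without cohomology, and these could contribute to the extension classes through Massey products. Excluding them in general is the conservativity conjecture.

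Our first result is that such summands cannot affect the third extension class, whatever the dimension $n$. Let $H$ be the LMHS of a maximal degeneration of Calabi-Yau $n$-folds over a number field, with monodromy logarithm $N$. We show (Theorem \ref{main}) that
\[
\Gr^W_3H=0\quad\Longrightarrow\quad N^{n-3}H\ \text{ is a mixed Artin-Tate motive.}
\]
The hypothesis holds at every large complex structure limit. For a principal variation over $\QQ$, the class in $\CC/\QQ(3)$ therefore lies in $\QQ\,\zeta(3)$ (Theorem \ref{principal}).

Our second result concerns fourfolds, with any number of moduli. At a large complex structure limit the whole LMHS is a mixed Artin-Tate motive, and all its Tate subquotients come from $K$-theory (Theorem \ref{four}).

The idea is to prove a statement about the morphism $N^{n-3}$ in place of one about the limit motive. The minimal model program controls the zero-cycles of the special fiber (\S3). By duality, the limit motive then has Hodge types in $[1,n-1]^2$ in a motivic sense, up to Tate objects. So $N^{n-3}$ maps a motive with types $\le n-1$ to one with types $\ge n-2$. Such a morphism factors through $1$-motives, where cohomology detects everything (\S4). The consequences are drawn in \S5.

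We do not prove the conjecture in full, and two questions stand out. The first is the class in $\CC/\QQ(5)$, which is the one at issue for the $G_2$-family of \cite{dSKP}. Our argument would reach it if one-cycles could be controlled as zero-cycles are (Remark \ref{five}). The second is to identify the rational coefficient of $\zeta(3)$ without a mirror.

\section{Limit motives and extension classes}

Let $k\subset\CC$ be a number field. All motives, Chow groups and Hodge structures have rational coefficients.

\subsection{Motives}

Write $\cD=DM_{gm}(k)$ for Voevodsky's category, $M(Y)$ for the motive of a variety $Y$, and $h(Y)=M(Y)^\vee$. An object $M$ of $\cD$ has cohomology objects $H^i(M)$ in the Tannakian category of Nori motives over $k$, and these have underlying mixed Hodge structures (MHS). The Nori and Hodge realizations extend to motives over a base and commute with the six operations \cite{Tu}.

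Let $\cT\subset\cD$ be the thick subcategory generated by Tate twists of Artin motives. It has a $t$-structure \cite{Le,Wi}, in whose heart
\[
\Ext^1(\QQ(0),\QQ(m))=K_{2m-1}(k)_\QQ\qquad(m\ge1).
\]
The heart embeds fully faithfully in Nori motives, with image closed under subquotients (cf.\ \cite[\S2]{DG}). Indeed, the realization is fully faithful on semisimple objects, and it is injective on $\Ext^1$ by Borel's theorem applied to all complex embeddings. We call the objects of the image \emph{mixed Artin-Tate}. Every subquotient of $H^i(T)$ with $T\in\cT$ is of this kind. The property may be checked after a finite extension of $k$, since a motive is a summand of the direct image of its pullback.

Let $R_m(k)\subset\CC/\QQ(m)$ be the image of $K_{2m-1}(k)_\QQ$ under the Hodge realization. Thus $R_1(k)$ is spanned by $\log k^*$, and $R_3(\QQ)=\QQ\,\zeta(3)$.

For $a\in\ZZ$, define thick subcategories
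\[
\cD_{\ge a}=\langle h(Y)(-a)\rangle,\qquad \cD_{\le a}=\langle M(Y)(-a)\rangle,
\]
where $Y$ runs over smooth projective varieties. Duality exchanges $\cD_{\ge a}$ and $\cD_{\le-a}$, and $\cD_{\le0}$ is the category of effective motives. The Hodge types $(p,q)$ of an object of $\cD_{\ge a}$ satisfy $p,q\ge a$, and those of an object of $\cD_{\le a}$ satisfy $p,q\le a$.

\subsection{Limits}\label{limits}

Let $\bar S$ be a smooth $k$-variety with \'etale coordinates $t_1,\dots,t_r$ whose only common zero is a point $x\in\bar S(k)$. Put $S=\{t_1\cdots t_r\ne0\}$, and let $\imath:x\to\bar S$ and $\jmath:S\to\bar S$ be the inclusions. Let $f:X\to S$ be smooth and projective, with geometrically connected fibers of dimension $n\ge3$. Assume that the local monodromies of $R^nf_*\QQ$ at $x$ are unipotent, with logarithms $N_1,\dots,N_r$, and set $N=\sum N_i$.

Let $\cK$ be the Kummer extension of $\QQ(-1)$ by $\QQ(0)$ on $\GG_m$. The algebra $\Log=\varinjlim\mathrm{Sym}^j\cK$ comes with a morphism $\Log\to\Log(-1)$. Following \cite[\S3.6]{Ay}, put
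\[
M=\imath^*\jmath_*\bigl(f_*\QQ\otimes t_1^*\Log\otimes\cdots\otimes t_r^*\Log\bigr),\qquad H=H^n(M).
\]
The Betti realization of $H$ is the space of multivalued flat sections of $R^nf_*\QQ$ near $x$. So $H$ is a Nori motive, and its Hodge realization is the LMHS in the coordinates $t_i$. By construction, the $N_i:H\to H(-1)$ and the cup product $Q:H\otimes H\to\QQ(-n)$ are morphisms of Nori motives. A correspondence $e\in\CH^n(X\times_SX)$ acts on $M$ and commutes with the $N_i$. We suppress Tate twists when writing images such as $N_iH$.

For $a\in\ZZ_{>0}^r$ we may pull the family back to the curve $t_i=s^{a_i}$. Base change and the multiplication of $\Log$ give a morphism from $H$ to the limit along this curve. It is bijective on Betti realizations, hence an isomorphism of Nori motives. The monodromy logarithm along the curve is $N_a=\sum a_iN_i$, and all the $N_a$ have the same weight filtration.

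After multiplying $a$ by an integer and enlarging $k$, we reach the \emph{semistable case}. By this we mean that $r=1$, that $X$ extends to a smooth variety $\cX$ projective over $\bar S$, and that the fiber $\cX_0=\bigcup Y_i$ over $x$ is a reduced simple normal crossing divisor with geometrically irreducible strata. Then $H^i(M)$ realizes to the LMHS of $R^if_*\QQ$ for every $i$.

\begin{lem}\label{ayoub}
In the semistable case, $M\in\cD$ and $M^\vee\cong M(n)[2n]$. The cone of the specialization map $h(\cX_0)\to M$ lies in $\cD_{\ge1}$.
\end{lem}

\begin{proof}
The motive $M$ is the direct image of Ayoub's unipotent nearby motive $\Upsilon\QQ$ on $\cX_0$, which here equals the total nearby motive. Self-duality follows from \cite[Thm.~3.5.20]{Ay}. By \cite[Thm.~3.3.44]{Ay}, the restriction of $\Upsilon\QQ$ to $Y_i$ is $u_*\QQ$, where $u$ is the inclusion of $Y_i\setminus\bigcup_{j\ne i}Y_j$. By purity, the cone of $\QQ\to u_*\QQ$ is an iterated extension of shifts of $\QQ_{Y_J}(1-|J|)$, where $Y_J=\bigcap_{j\in J}Y_j$, $i\in J$ and $|J|\ge2$. Mayer-Vietoris for the cover $\{Y_i\}$ now shows that the cone of $h(\cX_0)\to M$ is built from shifts of motives $h(Y_I)(-j)$ with $j\ge1$.
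\end{proof}

\subsection{The conjecture and the results}

A \emph{Tate subquotient of length $m\ge1$} of a MHS is a subquotient which is an extension of $\QQ(-p-m)$ by $\QQ(-p)$ for some $p$. It has a class in $\CC/\QQ(m)$. Here is the rational form of the prediction of \cite{GGK} about such classes; see also \cite[\S2]{dSKP}.

\begin{conj}\label{ggk}
The class of a Tate subquotient of length $m$ of the LMHS lies in $R_m(k)$.
\end{conj}

If $\Gr^WH$ involves nontrivial Artin motives, one should first enlarge $k$ so as to split them.

\begin{defn}
We call $f$ a \emph{maximal Calabi-Yau degeneration} if $N^n\neq0$ on $H$ and every geometric fiber is birational to a projective variety with canonical singularities and trivial canonical class. Then $F^nH$ is a line $\CC\omega$, of type $(n,n)$. We call $x$ a \emph{large complex structure limit} if moreover the vectors $N_i\omega$ span $\Gr_F^{n-1}H$.
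\end{defn}

The last condition is automatic when $h^{n-1,1}=1$. Since the $N_i\omega$ have type $(n-1,n-1)$, it implies, by the symmetries of the LMHS, that
\begin{equation}\label{types}
h^{p,q}(H)=0\quad\text{if }p\ne q\text{ and one of }p,q\text{ is in }\{0,1,n-1,n\}.
\end{equation}
So at a large complex structure limit both parts of the next theorem apply to $H$.

\begin{thm}\label{main}
Let $f$ be a maximal Calabi-Yau degeneration.

\textup{(i)} Let $V=H$, or more generally $V=eH$ for a correspondence $e$. If $\Gr_3^WV=0$, then $N_{i_1}\cdots N_{i_{n-3}}V$ is mixed Artin-Tate for all $i_1,\dots,i_{n-3}$.

\textup{(ii)} If $\Gr_3^WH=0$ and $\Gr_4^WH$ has type $(2,2)$, then $W_4H$ is mixed Artin-Tate.
\end{thm}

Suppose next that $r=1$ and that $\cV\subset R^nf_*\QQ$ is a principal sub-VHS, so that $h^{p,n-p}(\cV)=1$ for $0\le p\le n$. Its limit $V$ contains $\omega$, so it is free of rank one over $\QQ[N]/(N^{n+1})$. Choose a rational generator $v$ and scale $\omega$ so that
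\begin{equation}\label{xi}
\omega=\exp\Bigl(\sum_{m=1}^n\xi_mN^m\Bigr)v .
\end{equation}
The classes $\xi_m\in\CC/\QQ$ do not depend on $v$, and they determine the limiting period matrix.

\begin{thm}\label{principal}
Let $\cV$ be a principal sub-VHS in a maximal Calabi-Yau degeneration with $r=1$. Assume that $\cV$ is the image of a correspondence, or that the fibers have $h^{n-1,1}=1$. Then $\xi_m=0$ for even $m$, and
\[
2\pi i\,\xi_1\in R_1(k),\qquad(2\pi i)^3\xi_3\in R_3(k).
\]
Conjecture \ref{ggk} holds for all Tate subquotients of $V$ of length at most $4$. If $k=\QQ$, then $\xi_3=q\,\zeta(3)/(2\pi i)^3$ with $q\in\QQ$.
\end{thm}

\begin{thm}\label{four}
At a large complex structure limit of Calabi-Yau fourfolds, $H$ is mixed Artin-Tate. Let $k'/k$ be a finite extension over which $\Gr^WH$ is a sum of Tate motives. Then the class of every Tate subquotient of $H$ of length $m$ lies in $R_m(k')$.
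\end{thm}

\section{Zero-cycles and minimal models}

In the semistable case, consider for $c\ge0$ the condition
\begin{equation}\tag{$\mathrm T_c$}
\text{there is a triangle }T\to M\to B\to T[1]\text{ with }T\in\cT,\ B\in\cD_{\ge c}.
\end{equation}
By Lemma \ref{ayoub}, $(\mathrm T_0)$ always holds. This section proves the following.

\begin{prop}\label{T1}
A semistable maximal Calabi-Yau degeneration satisfies $(\mathrm T_1)$.
\end{prop}

The strata of $\cX_0$ need not be rationally connected, while a minimal model is singular. We therefore follow the zero-cycles through the minimal model program (MMP). The method is the collapsing argument of de Fernex, Koll\'ar and Xu \cite{dFKX}, with coefficients; compare also \cite{Bu}.

Work over an algebraically closed field $K\supset k$. For a projective variety $V$, let $A(V)$ be the group $\CH_0$ of a resolution of $V$. It is a birational invariant, generated by the points of any smooth dense open subset. If $V\to Z$ is dominant with rationally connected general fiber, then
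\begin{equation}\label{rc}
A(V)\xrightarrow{\ \sim\ }A(Z).
\end{equation}
Indeed, a multisection divided by its degree gives the inverse, as one checks on general points.

Let $\cX\to\bar S$ be projective, with $\cX_0=\sum Y_i$ reduced and $(\cX,\cX_0)$ a $\QQ$-factorial dlt pair. Its \emph{strata} are the connected components of the intersections of the $Y_i$. They are normal, they are the log canonical centers, and the pair has simple normal crossings at their generic points \cite[Thm.~4.16]{Ko}. An inclusion of strata $W\subset V$ thus induces a map $A(W)\to A(V)$ sending a general point to itself, compatibly with composition. We obtain a chain complex
\[
C_p(\cX,A)=\bigoplus_{\dim V=n-p}A(V),
\]
with a degree map to the chain complex $C_\bullet(\cX,\QQ)$ of the dual complex.

\begin{lem}\label{step}
Let $\cX\dashrightarrow\cX^+$ be a divisorial contraction or flip of the $(K_\cX+\cX_0)$-MMP over $\bar S$. There are quasi-isomorphisms $C_\bullet(\cX^+,A)\to C_\bullet(\cX,A)$ and $C_\bullet(\cX^+,\QQ)\to C_\bullet(\cX,\QQ)$, compatible with the degree.
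\end{lem}

\begin{proof}
Let $\pi:\cX\to Z$ be the contraction of the extremal ray $R$. Call a stratum \emph{contracted} if it lies in the exceptional locus of $\pi$. The strata of $\cX^+$ are the birational transforms of the other strata \cite[Lemma~16]{dFKX}. So the complexes of $\cX^+$ are subcomplexes of those of $\cX$, and the quotients are indexed by the contracted strata. We must show that the quotients are acyclic.

Suppose first that $Y_i\cdot R=0$ for all $i$. Then $Y_i=\pi^*Z_i$ for effective $\QQ$-Cartier divisors $Z_i$. Let $V$ be a connected component of $\bigcap_{i\in I}Y_i$. As $\pi$ has connected fibers, $V=\pi^{-1}\pi(V)$, and $\pi(V)$ is a connected component of $\bigcap_{i\in I}Z_i$. Hence $\dim\pi(V)\ge n+1-|I|=\dim V$. The fiber of $\pi$ through a general point of $V$ is therefore a point, and no stratum is contracted.

Otherwise some component $Y_0$ has $Y_0\cdot R>0$, because $\cX_0\cdot R=0$. In this situation Cases 1 and 2 in the proof of \cite[Thm.~19]{dFKX} establish the following. The map $V\mapsto V\cap Y_0$ is a bijection from the contracted strata not contained in $Y_0$ to those contained in $Y_0$, and $\pi(V\cap Y_0)=\pi(V)$.

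For any stratum $V$ we have $R^1\pi_*\mathcal I_V=0$, since $V$ is a log canonical center and $-(K_\cX+\cX_0)$ is $\pi$-ample \cite[Thm.~8.1]{Fu}. So $\mathcal O_Z\to\pi_*\mathcal O_V$ is surjective, and $V\to\pi(V)$ has connected fibers. By adjunction the general fiber carries a dlt log Fano structure, which can be perturbed to a klt one. It is thus rationally connected \cite{Zh}. For a contracted $V\not\subset Y_0$, we apply \eqref{rc} to both $V$ and $V\cap Y_0$, and find that
\[
A(V\cap Y_0)\longrightarrow A(V)
\]
is an isomorphism. The quotient complex is therefore the cone of an isomorphism of complexes. The same holds with coefficients $\QQ$.
\end{proof}

\begin{lem}\label{degree}
For a semistable maximal Calabi-Yau degeneration, the degree $C_\bullet(\cX,A)\to C_\bullet(\cX,\QQ)$ is a quasi-isomorphism.
\end{lem}

\begin{proof}
The fibers over $S$ have good minimal models. By \cite[Thm.~2.12, Cor.~2.9]{HX}, the $K_\cX$-MMP over $\bar S$ with scaling of an ample divisor ends with a good minimal model $\cX'$. This is also a $(K_\cX+\cX_0)$-MMP, as $\cX_0$ is a fiber. Since the fibers have Kodaira dimension zero, $K_{\cX'}+\cX'_0\sim_\QQ0$ over $\bar S$. By Lemma \ref{step} it suffices to treat $\cX'$.

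The group $W_0H$ is the $n$-th cohomology of the dual complex, and it is nonzero because $N^n\ne0$. So $\cX'$ has a zero-dimensional stratum. All minimal strata of $\cX'$ have the same dimension \cite[Thm.~4.40]{Ko}. Hence every stratum $V$ contains a zero-dimensional one.

With its different, $V$ is a dlt log Calabi-Yau pair. If such a pair dominates a non-uniruled variety, then so does each coefficient-one component of its boundary \cite[Prop.~19]{KX}. Descending along a chain of strata from $V$ to a point, we see that the maximal rationally connected quotient of $V$ is a point. Thus $A(V)=\QQ$ for every stratum of $\cX'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{T1}]
The motive $M(\cX_0)$ is represented by the complex of its strata. Sending each stratum to a point gives a morphism to $C_\bullet(\cX,\QQ)\otimes\QQ(0)\in\cT$. Its cone $E$ is represented by a bounded complex of smooth projective varieties.

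We use the criterion of Bondarko and Sosnilo \cite[Thm.~3.2.1]{BoS}: such a motive lies in $\cD_{\le-1}$ if applying $\CH_0$ to the complex gives an exact sequence over every function field over $k$. Lemma \ref{degree} gives exactness over algebraically closed fields. Exactness over other fields follows by taking Galois invariants, since coefficients are rational. So $E\in\cD_{\le-1}$.

Dualizing, we get $T\to h(\cX_0)$ with $T\in\cT$ and cone in $\cD_{\ge1}$. By Lemma \ref{ayoub}, the composite $T\to M$ also has its cone in $\cD_{\ge1}$.
\end{proof}

\section{Monodromy and 1-motives}

Let $\cE\subset\cD_{\le0}\cap\cD_{\ge-1}$ be the thick subcategory generated by the $M(Y)$ with $\dim Y\le1$. It is stable under $L\mapsto L^\vee(1)$.

\begin{prop}[\cite{Or,BK,Vo2}]\label{alb}
\textup{(i)} The category $\cE$ is equivalent to the bounded derived category of Deligne $1$-motives up to isogeny over $k$, compatibly with Hodge realizations. The category of $1$-motives up to isogeny has cohomological dimension at most one.

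\textup{(ii)} For $B\in\cD_{\ge-1}$ there is a morphism $u:L_B\to B$ with $L_B\in\cE$, through which every morphism from an object of $\cD_{\le0}$ to $B$ factors. It identifies $H^i(L_B)$ with the largest sub-MHS of $H^i(B)$ with types in $\{-1,0\}^2$.
\end{prop}

Here $L_B=\underline{\Hom}(B^\vee(1),\QQ(1))$, the internal Hom being taken in effective motivic complexes. This is the functor $\mathrm{RPic}$ of \cite{BK}. The factorization property is adjunction together with Voevodsky's cancellation theorem. The last assertion is dual to the compatibility of the motivic Albanese functor with Hodge realization.

Note that $u$ is an isomorphism on $\Gr^W_{-1}H^i$ for all $i$. Dually, each $A\in\cD_{\le0}$ has a morphism $A\to L^A$ with $L^A\in\cE$ which is an isomorphism on all $\Gr^W_{-1}H^i$, and through which every morphism from $A$ to an object of $\cD_{\ge-1}$ factors.

Recall that a morphism vanishes in the Verdier quotient $\cD/\cT$ if and only if it factors through an object of $\cT$.

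\begin{prop}\label{width}
Let $g:A\to B$ be a morphism with $A\in\cD_{\le b+1}$ and $B\in\cD_{\ge b}$. If $g$ is zero on $\Gr^W_{2b+1}H^i$ for all $i$, then $g$ vanishes in $\cD/\cT$.
\end{prop}

\begin{proof}
After a twist we may take $b=-1$. Then $g$ factors as
\[
A\longrightarrow L^A\xrightarrow{\ \varphi\ }L_B\longrightarrow B,
\]
and $\varphi$ is zero on all $\Gr^W_{-1}H^i$. By Proposition \ref{alb}(i), $L^A=\bigoplus P_i[-i]$ and $L_B=\bigoplus P'_i[-i]$ for $1$-motives $P_i,P_i'$. Put $G_i=W_{-1}P_i$ and $G'_i=P'_i/W_{-2}P_i'$. Lattices and tori belong to $\cT$. So in $\cD/\cT$ the morphism $\varphi$ is isomorphic to the composite
\[
\bigoplus G_i[-i]\longrightarrow L^A\longrightarrow L_B\longrightarrow\bigoplus G'_i[-i].
\]
Its components lie in $\Hom(G_i,G'_i)$ and $\Ext^1(G_i,G'_{i-1})$.

The $G_i$ have weights $\le-1$ and the $G'_i$ have weights $\ge-1$. A morphism $G_i\to G_i'$ which is zero on $\Gr^W_{-1}$ is therefore zero. Also $\Ext^1(P,P')=0$ for pure $1$-motives $P,P'$ of weights $w\le w'$: the weight filtration splits an extension if $w<w'$, and semisimplicity does if $w=w'$. Hence $\Ext^1(G_i,G'_{i-1})=0$, and the composite vanishes.
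\end{proof}

We now apply this to the monodromy. No Calabi-Yau hypothesis is made in the next statement.

\begin{thm}\label{factor}
In the semistable case, assume $(\mathrm T_c)$, and suppose that $m:=2c+1\le n$.

\textup{(i)} Let $e$ be a correspondence with $\Gr^W_m(eH)=0$. Then
\[
N^{n-m}e:M\longrightarrow M(m-n)
\]
factors through an object of $\cT$. Hence $N^{n-m}eH$ is mixed Artin-Tate.

\textup{(ii)} If $\Gr^W_mH=0$ and $\Gr^W_{m+1}H$ has type $(c+1,c+1)$, then $W_{m+1}H$ is mixed Artin-Tate.
\end{thm}

\begin{proof}
Let $T\to M\to B$ be as in $(\mathrm T_c)$. Objects of $\cT$ have only even weights. So $M\to B$ is an isomorphism on graded pieces of odd weight, and the odd weights of $M$ are at least $m$.

(i) By self-duality of $M$, there is a morphism $A\to M$ with cone in $\cT$, where $A=B^\vee(-n)[-2n]\in\cD_{\le n-c}$. On the other hand $B(m-n)$ lies in $\cD_{\ge c+n-m}=\cD_{\ge n-c-1}$. In $\cD/\cT$, the morphism $N^{n-m}e$ is isomorphic to the composite
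\[
A\longrightarrow M\longrightarrow M(m-n)\longrightarrow B(m-n).
\]
By Proposition \ref{width} with $b=n-c-1$, it is enough to show that
\[
N^{n-m}e:\Gr^W_{2n-m}H^i(M)\longrightarrow\bigl(\Gr^W_mH^i(M)\bigr)(m-n)
\]
vanishes for every $i$.

For $i=n$ its image lies in $\Gr^W_m(eH)=0$. For $i<n$, a power of $N$ identifies the source with a twist of $\Gr^W_{m-2(n-i)}H^i(M)$. This is zero, because the weight is odd and less than $m$. For $i>n$, the target is Poincar\'e dual to a twist of $\Gr^W_{2n-m}H^{2n-i}(M)$, which was just seen to vanish.

So $N^{n-m}e$ factors through some $T'\in\cT$, and $N^{n-m}eH$ is a subquotient of $H^n(T')$.

(ii) Apply Proposition \ref{alb}(ii) to $B(c+1)$, and take the summand in degree $n$. We get a $1$-motive $P$ and a morphism $P(-c-1)[-n]\to B$. Its image in $H^n(B)$ is the largest sub-MHS with types in $\{c,c+1\}^2$. Since $\Gr^W_mH=0$, the abelian part of $P$ is zero, so $P\in\cT$.

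Let $C$ be the cone of $P(-c-1)[-n]\to B$, and let $T''$ be the fiber of $M\to C$. By the octahedral axiom, $T''\in\cT$. The image of $W_{m+1}H$ in $H^n(B)$ has types in $\{c,c+1\}^2$, by the hypothesis on $\Gr^W_{m+1}H$. It therefore dies in $H^n(C)$, and $W_{m+1}H$ is contained in the image of $H^n(T'')$.
\end{proof}

\section{Calabi-Yau variations}

\subsection{The images of the monodromy operators}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $a\in\ZZ^r_{>0}$. As in \S\ref{limits}, we pass to a semistable degeneration along a curve, without changing $H$ and with monodromy logarithm a multiple of $N_a$. It is again a maximal Calabi-Yau degeneration. By Proposition \ref{T1}, Theorem \ref{factor} applies with $c=1$. This gives (ii), and shows that $N_a^{n-3}V$ is mixed Artin-Tate.

Every monomial of degree $n-3$ in the $N_i$ is a linear combination of finitely many $N_a^{n-3}$. Its image is thus a submotive of a finite sum of mixed Artin-Tate motives, which proves (i).
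\end{proof}

\subsection{Principal variations}

\begin{proof}[Proof of Theorem \ref{principal}]
Let $Q$ be a polarization of $\cV$. By symmetry $Q(v,N^jv)=0$ when $n-j$ is odd. Multiplying $v$ by a rational even polynomial in $N$, we arrange that $Q(v,N^jv)=0$ for all $j<n$. We also have $Q(\omega,N^j\omega)=0$ for $j<n$. By \eqref{xi}, this reads
\[
Q\Bigl(v,\ \exp\Bigl(2\sum_{m\text{ even}}\xi_mN^m\Bigr)N^jv\Bigr)=0\qquad(0\le j<n).
\]
So the even $\xi_m$ vanish.

Let $P=V/\ker N^{n-3}$, which is free of rank one over $\QQ[N]/(N^4)$ and isomorphic to a twist of $N^{n-3}V$. If $\cV$ is the image of a correspondence, Theorem \ref{main}(i) applies to $V$. If $h^{n-1,1}=1$, it applies to $H$. In that case $\Gr_1^WH=\Gr^W_3H=0$ by \eqref{types}, and $\Gr_0^WH$ and $\Gr_2^WH$ have rank one. So $N$ has only one Jordan block of size at least $n-2$, and $P=H/\ker N^{n-3}$. In both cases $P$ is a mixed Artin-Tate motive and $N:P\to P(-1)$ is a morphism of motives.

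Let $G$ be the motivic Galois group of $P\oplus\QQ(1)$. The generators of the $\QQ[N]$-module $P$, taken modulo scalars, form a $G$-equivariant torsor under
\[
1+N\QQ[N]/(N^4)\ \xrightarrow[\ \log\ ]{\sim}\ \QQ(1)\oplus\QQ(2)\oplus\QQ(3).
\]
For $m\le3$ this gives a class in $H^1(G,\QQ(m))$, that is, an extension of $\QQ(0)$ by $\QQ(m)$ in mixed Artin-Tate motives. So we obtain an element of $K_{2m-1}(k)_\QQ$. Its Hodge realization is the difference between the point $\omega$ of the torsor and the rational point $v$, namely $\pm(2\pi i)^m\xi_m$. Hence $(2\pi i)^m\xi_m\in R_m(k)$.

Finally, the Mumford-Tate group of $V\oplus\QQ(1)$ is $\GG_m\ltimes U$. The group $U$ commutes with $N$, so $\mathrm{Lie}\,U$ is a sum of some of the lines $\QQ N^m$. The extensions of $\QQ(0)$ by $\QQ(m)$ in the Tannakian category generated by $V\oplus\QQ(1)$ are classified by $\Hom_{\GG_m}(\mathrm{Lie}\,U,\QQ(m))$. This space is spanned by the coefficient of $N^m$. By the torsor construction applied to the MHS $V$, the corresponding extension has class $\pm(2\pi i)^m\xi_m$. The class of any Tate subquotient of length $m$ is thus a rational multiple of $(2\pi i)^m\xi_m$, and lies in $R_m(k)$ for $m\le4$.
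\end{proof}

The basis $\omega,N\omega,\dots,N^n\omega$ of $V_\CC$ corresponds to the Frobenius basis of the Picard-Fuchs equation, written in powers of $\log(t)/2\pi i$.

\begin{cor}
In Theorem \ref{principal}, let $k=\QQ$ and $n\le4$. After rescaling $t$ by a root of a rational number, the global monodromy matrices of $\cV$ in the Frobenius basis have entries in $\QQ[\zeta(3)/(2\pi i)^3]$.
\end{cor}

\begin{proof}
Such a rescaling makes $\xi_1=0$. By \eqref{xi}, the Frobenius basis is then the image of a rational basis under $1+q\,\zeta(3)N^3/(2\pi i)^3$.
\end{proof}

\begin{rem}\label{five}
Let $\cV$ be the image of a correspondence. If $(\mathrm T_c)$ holds and $2c+1\le n$, the same proof gives $(2\pi i)^m\xi_m\in R_m(k)$ for all $m\le2c+1$. In particular, $(\mathrm T_2)$ would give Conjecture \ref{ggk} for $V$ when $n=5$ or $6$. Beyond $(\mathrm T_1)$, this is a condition of Bloch type on the one-cycles of the special fiber. We have not proved it.
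\end{rem}

\subsection{Fourfolds}

\begin{proof}[Proof of Theorem \ref{four}]
For $n=4$, \eqref{types} says that all Hodge types of $H$ are of the form $(p,p)$. The $N_i\omega$ span $\Gr^W_6H$, so
\[
W_6H=W_4H+\sum_iN_iH .
\]
Each term on the right is mixed Artin-Tate by Theorem \ref{main}. Hence so is $W_6H$.

Let $\mathcal G_0$ be the subgroup of Nori's motivic Galois group which acts trivially on all mixed Artin-Tate motives. These form a Tannakian subcategory closed under subquotients, so it suffices to show that $\mathcal G_0$ acts trivially on $H$. An element $g\in\mathcal G_0(\CC)$ preserves the symmetric form $Q$ and fixes $W_6H$ pointwise. Therefore
\[
w:=g\omega-\omega\ \in\ (W_6H_\CC)^\perp=W_0H_\CC .
\]
This line is isotropic, so $0=Q(g\omega,g\omega)-Q(\omega,\omega)=2Q(\omega,w)$. As $\omega$ pairs nontrivially with $W_0H_\CC$, we get $w=0$. Since $H_\CC=W_6H_\CC\oplus\CC\omega$, the element $g$ acts trivially, and $H$ is mixed Artin-Tate.

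It remains to treat Tate subquotients, which a priori are only Hodge-theoretic. Over $k'$, the motivic Galois group of $H\oplus\QQ(1)$ is $\GG_m\ltimes U$. We claim that $U$ is commutative.

The Lie algebra of $U_\CC$ lies in the algebra $\mathfrak u$ of $Q$-skew endomorphisms of $H_\CC$ which lower $W$ and commute with all $N_i$. Use the Deligne splitting $H_\CC=\bigoplus I^{p,p}$, and write $\mathfrak u=\bigoplus_{j=1}^4\mathfrak u_j$ with $\mathfrak u_j$ of type $(-j,-j)$. Skewness gives $\mathfrak u_4=0$.

Let $y\in\mathfrak u_1$. After subtracting a combination of the $N_i$, we may assume that $y\omega=0$. Then $y$ kills $I^{4,4}$ and also $I^{3,3}=\sum\CC N_i\omega$. Its remaining components $I^{2,2}\to I^{1,1}\to I^{0,0}$ are adjoint to these up to sign, so $y=0$. Thus $\mathfrak u_1$ is spanned by the $N_i$ and is central. All other brackets land in degree at least $4$, and the claim follows.

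The Mumford-Tate group of $H\oplus\QQ(1)$ is a subgroup $\GG_m\ltimes U'$ with $U'\subset U$. Since $U$ is commutative, the Hodge realization on extensions of $\QQ(0)$ by $\QQ(m)$, in the categories generated by $H\oplus\QQ(1)$, is the restriction map
\[
\Hom_{\GG_m}(\mathrm{Lie}\,U,\QQ(m))\longrightarrow\Hom_{\GG_m}(\mathrm{Lie}\,U',\QQ(m)).
\]
This map is surjective because $\GG_m$ is reductive. So every Tate subquotient of $H$ is the realization of an extension of Tate motives over $k'$, and its class lies in $R_m(k')$.
\end{proof}

\end{document}
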